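\documentclass{amsart}

\usepackage{amsmath, amssymb, latexsym, hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\prend}{$\hfill \Box$}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}

\begin{document}

\title{Inscribed ellipsoids and the optimal exponent in Dvoretzky's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that for $k\gr 3$ and $0<\varepsilon\ls 1/2$, every convex body of dimension $n\gr (C/\varepsilon)^{(k-1)/2}\log(1/\varepsilon)$ has, through any interior point, a $k$-dimensional section within $1+\varepsilon$ of a Euclidean ball. The exponent $(k-1)/2$ is optimal, and this answers a question of Klartag and Moshe, who obtained $(k+1)/2$. The proof rests on an extension of Archimedes' hat-box theorem to the ellipsoids inscribed in an arbitrary convex body. For the average distortion we obtain the exact order, with no logarithmic factor.
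\end{abstract}

\maketitle

\section{Introduction}

The purpose of this note is to determine the power of $\varepsilon$ in the almost isometric form of Dvoretzky's theorem \cite{Dvo}. For $k\gr 2$ and $\varepsilon>0$ let $N(k,\varepsilon)$ be the least integer with the following property: if $n\gr N(k,\varepsilon)$ and $K\subseteq\mathbb R^n$ is a convex body with the origin in its interior, then there exist a $k$-dimensional subspace $F$ and a centered ellipsoid $\mathcal E\subseteq F$ such that
\begin{align} \label{eq:section}
\mathcal E\subseteq K\cap F\subseteq (1+\varepsilon)\mathcal E.
\end{align}
When $K$ is the unit ball of a normed space, this means that $d(F,\ell_2^k)\ls 1+\varepsilon$. It is well known that the cube forces $N(k,\varepsilon)\gr (2\varepsilon)^{-(k-1)/2}$. For $k=2$ this is the correct order, by a topological argument of Gromov (see \cite{Mil2}).

For $k\gr 3$ the general upper bounds remained exponential in $1/\varepsilon$ for a long time. In the symmetric case, Milman's method \cite{Mil1}, as sharpened by Gordon \cite{Go}, requires dimension $\exp(Ck/\varepsilon^2)$. This was improved by Schechtman \cite{Sch}, and then by Paouris and Valettas \cite{PV-dich} to $\exp(Ck\varepsilon^{-1}\log\frac1\varepsilon)$. Polynomial bounds were available for special classes, such as spaces with a symmetric basis \cite{BL}. Another such class comes from the variance method of Paouris and Valettas \cite[Theorem 3.1]{PV-var}: every $X=(\mathbb R^n,\|\cdot\|)$ has a $(1+\varepsilon)$-Euclidean subspace of dimension $c\log\frac1\beta/\log\frac1\varepsilon$, where $\beta={\rm Var}\|Z\|/(\mathbb E\|Z\|)^2$ and $Z$ is a standard Gaussian vector. One always has $\beta\gtrsim 1/n$, so this dimension is at best $c\log n/\log\frac1\varepsilon$, and for $\ell_\infty^n$ it is only of order $\log\log n/\log\frac1\varepsilon$.

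Polynomial dependence for all bodies, a conjecture going back to Milman \cite{Mil2}, was recently established by Klartag and Moshe \cite{KM}. They proved that
\begin{align} \label{eq:KM}
N(k,\varepsilon)\ls \left(\frac C\varepsilon\right)^{\frac{k+1}2}\log\frac1\varepsilon,\qquad 0<\varepsilon<1/2,
\end{align}
by choosing a linear map uniformly among those which send $B_2^k$ into $K$. For the cube this is the $n\times k$ matrix whose rows are independent and uniform in the {\it ball} $B_2^k$, and for that matrix the exponent $(k+1)/2$ is what one gets. Gordon, Litvak, Pajor and Tomczak-Jaegermann \cite{GLPT} had shown that rows uniform on the {\it sphere} $S^{k-1}$ give the exponent $(k-1)/2$ for the cube. Klartag and Moshe leave two questions open: whether the sphere construction can be extended to general convex bodies, and whether the exponent in \eqref{eq:KM} can be lowered to $(k-1)/2$ when $k\gr 3$.

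We answer both questions affirmatively. Our main result (Theorem \ref{thm:main}) implies that for all $k\gr 3$ and $0<\varepsilon\ls 1/2$,
\begin{align} \label{eq:main-intro}
\left(\frac1{2\varepsilon}\right)^{\frac{k-1}2}\ls N(k,\varepsilon)\ls \left(\frac C\varepsilon\right)^{\frac{k-1}2}\log\frac1\varepsilon .
\end{align}
The ellipsoid in \eqref{eq:section} may be taken to be a Euclidean ball, at the cost of changing $C$. For instance, every $n$-dimensional normed space has a three-dimensional subspace within $1+C(\log n)/n$ of $\ell_2^3$. Estimate \eqref{eq:KM} gives $1+C\sqrt{(\log n)/n}$, and $\ell_\infty^n$ does not allow better than $1+c/n$. If $k\gr\log\log\frac1\varepsilon$, the logarithm in \eqref{eq:main-intro} is absorbed in the constant $C$. For fixed $k\gr 3$ and $\varepsilon\to0$ we have not been able to remove it (see \S\ref{sec:log}).

The argument has two parts. The first is a lifting theorem. By Archimedes' theorem, deleting two coordinates of a uniform point of $S^{k-1}$ leaves a uniform point of $B_2^{k-2}$. We show that, for every $K$, the linear maps which send $B_2^k$ into $K$ carry an $O(k)$-invariant probability measure with the same property: deleting two columns leaves the uniform measure of Klartag and Moshe in dimension $k-2$. Thus we may estimate a $k$-dimensional embedding at the price of a $(k-2)$-dimensional one, which lowers the exponent by one.

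The second part is a comparison with the cube. In each fixed direction, our random embedding does at least as well, in distribution, as the sphere construction does for $\ell_\infty^n$. Besides \eqref{eq:main-intro}, this gives the exact order of the average distortion. It also shows that for $\varepsilon\lesssim(\log n)^{-2}$ the space $\ell_\infty^n$ is the worst one in Dvoretzky's theorem, up to a single dimension.

The paper is arranged as follows. Section 2 contains the notation and the classical facts we use. In Section 3 we state the lifting theorem and derive the main result from it, together with a version for several bodies. Section 4 is concerned with the extremal role of the cube. The proof of the lifting theorem, which is independent of Sections 3 and 4, is given in Section 5.

\medskip
\section{Notation and background material}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ for the standard inner product and norm, $B_2^k$ for the Euclidean unit ball, and $\sigma$ for the uniform probability measure on $S^{k-1}$. Volume is denoted by $|\cdot|$, and Banach-Mazur distance by $d(\cdot,\cdot)$. Matrices $T\in\mathbb R^{n\times k}$ are identified with linear maps $\mathbb R^k\to\mathbb R^n$, and $T^\ast$ is the transpose. The letters $C,c$ stand for positive absolute constants, not necessarily the same at each occurrence.

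All convex bodies in $\mathbb R^n$ are assumed to contain the origin in their interior. They need not be symmetric. The gauge of $K$ is $\|x\|_K=\max_{w\in K^\circ}\langle x,w\rangle$, where $K^\circ$ is the polar body. As in \cite{KM} we set
\begin{align} \label{eq:def-B}
\mathcal B_k(K):=\{T\in\mathbb R^{n\times k}: T(B_2^k)\subseteq K\}=\{T\in\mathbb R^{n\times k}: T^\ast(K^\circ)\subseteq B_2^k\}.
\end{align}
This is a symmetric convex body in $\mathbb R^{n\times k}$. Note that $\mathcal B_k(tK)=t\mathcal B_k(K)$ for $t>0$, and that $\mathcal B_k(K\cap L)=\mathcal B_k(K)\cap\mathcal B_k(L)$.

For $k\gr 3$ and $0<\alpha<\pi/2$, the measure of a cap of angular radius $\alpha$ in $S^{k-1}$ is
\begin{align} \label{eq:def-v}
v_k(\alpha):=\sigma(\{\theta:\langle\theta,e_1\rangle\gr\cos\alpha\})=\frac{\int_0^\alpha\sin^{k-2}t\,dt}{2\int_0^{\pi/2}\sin^{k-2}t\,dt}.
\end{align}
Archimedes' theorem states that the first $k-2$ coordinates of a uniform point of $S^{k-1}$ are uniformly distributed in $B_2^{k-2}$. In particular,
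\begin{align} \label{eq:arch}
|\{u\in B_2^{k-2}:\langle u,e_1\rangle>\cos\alpha\}|=v_k(\alpha)\,|B_2^{k-2}|.
\end{align}
We shall need the following standard estimates.

\begin{lemma} \label{lem:caps}
Let $k\gr 3$, $0<\alpha<\pi/2$ and $s=\sin\alpha$. Then:
\begin{itemize}
\item[\rm i.] $\frac{s^{k-1}}{k-1}\ls 2v_k(\alpha)\ls s^{k-1}$.
\item[\rm ii.] $v_{k+1}(\alpha)\ls s\,v_k(\alpha)$.
\item[\rm iii.] $v_k(\lambda\alpha)\gr\lambda^{k-1}v_k(\alpha)$ for all $0<\lambda\ls 1$.
\end{itemize}
\end{lemma}

\noindent{\it Proof.} The lower bound in (i) holds because $\int_0^\alpha\sin^{k-2}t\cos t\,dt=s^{k-1}/(k-1)$ and $\int_0^{\pi/2}\sin^{k-2}t\,dt\ls 1$. Substituting $\sin t=su$ in the numerator of \eqref{eq:def-v} and $\sin t=u$ in the denominator, we get
\begin{align*}
2v_k(\alpha)=s^{k-1}\,\mathbb E\phi(\xi_k),\qquad \phi(u)=\sqrt{\frac{1-u^2}{1-s^2u^2}},
\end{align*}
where $\xi_k$ has density proportional to $u^{k-2}(1-u^2)^{-1/2}$ on $(0,1)$. Since $\phi\ls 1$, this completes (i). Since $\phi$ is decreasing, $\mathbb E\phi(\xi_{k+1})=\mathbb E[\xi_k\phi(\xi_k)]/\mathbb E\xi_k\ls\mathbb E\phi(\xi_k)$, which gives (ii). Finally, (iii) follows from $\sin(\lambda t)\gr\lambda\sin t$ for $0\ls t\ls\pi/2$. \prend

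\medskip

Next we recall the rearrangement inequality of Rogers \cite{Rog} and Brascamp, Lieb and Luttinger \cite{BLL}, in the case of indicator functions. Let $D_1,\ldots,D_q\subseteq\mathbb R^\ell$ be compact sets of positive volume, let $D_i^{\#}$ be the closed centered Euclidean ball with the same volume as $D_i$, and let $w_1,\ldots,w_q\in\mathbb R^n$. Then
\begin{align} \label{eq:BLL}
|\{S\in\mathbb R^{n\times\ell}: S^\ast w_i\in D_i\ \ \forall i\}|\ls|\{S\in\mathbb R^{n\times\ell}: S^\ast w_i\in D_i^{\#}\ \ \forall i\}|.
\end{align}
The use of rearrangements for volumes of operator balls is not new; see \cite{PP}, \cite{Had} and \cite[\S4]{KM}. The form that we need is the following.

\begin{lemma} \label{lem:BLL}
Let $K_1,\ldots,K_m$ be convex bodies in $\mathbb R^n$, and let $D_1,\ldots,D_m\subseteq\mathbb R^\ell$ be compact sets with $|D_j|=s_j^\ell|B_2^\ell|$, where $s_j>0$. Then
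\begin{align*}
|\{S\in\mathbb R^{n\times\ell}: S^\ast(K_j^\circ)\subseteq D_j\ \ \forall j\}|\ls|\mathcal B_\ell(s_1K_1\cap\cdots\cap s_mK_m)|.
\end{align*}
\end{lemma}

\noindent{\it Proof.} For each $j$ choose finite sets $Y_j^1\subseteq Y_j^2\subseteq\cdots\subseteq K_j^\circ$ which span $\mathbb R^n$ and whose union is dense in $K_j^\circ$. By \eqref{eq:BLL}, for every $q$ the left-hand side is at most the volume of $\{S: S^\ast(Y_j^q)\subseteq s_jB_2^\ell\ \forall j\}$. These sets are compact, and by \eqref{eq:def-B} they decrease to $\bigcap_j\mathcal B_\ell(s_jK_j)$ as $q\to\infty$. \prend

\medskip
\section{Dvoretzky's theorem with the optimal exponent: The sphere method}

In this section we prove our main result. We formulate it in terms of the measure of a cap, since in that form it holds for every distortion, small or large.

\begin{theorem} \label{thm:main}
Let $k\gr 3$ and $\varepsilon>0$. Define $\alpha\in(0,\pi/2)$ by $\cos\alpha=1/(1+\varepsilon)$ and set $v=v_k(\alpha)$. Then
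\begin{align} \label{eq:main}
\frac1{2v}\ls N(k,\varepsilon)\ls 1+\frac ev\log\frac{k^{k-1}}v.
\end{align}
In particular, for $0<\varepsilon\ls 1/2$ we have
\begin{align} \label{eq:main-2}
\left(\frac1{2\varepsilon}\right)^{\frac{k-1}2}\ls N(k,\varepsilon)\ls\left(\frac C\varepsilon\right)^{\frac{k-1}2}\log\frac1\varepsilon.
\end{align}
\end{theorem}

The random embedding is supplied by the next theorem, whose proof we defer to \S5.

\begin{theorem}[lifting] \label{thm:lift}
Let $K$ be a convex body in $\mathbb R^n$ and let $k\gr 3$. There exists a random $n\times k$ matrix $T$ with the following properties:
\begin{itemize}
\item[\rm i.] $T\in\mathcal B_k(K)$ almost surely.
\item[\rm ii.] $TU$ has the same distribution as $T$, for every $U\in O(k)$.
\item[\rm iii.] The matrix formed by the first $k-2$ columns of $T$ is uniformly distributed in $\mathcal B_{k-2}(K)$.
\end{itemize}
\end{theorem}

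For $K=[-1,1]^n$ we have $\mathcal B_k(K)=(B_2^k)^n$. By Archimedes' theorem, the matrix $\Theta$ whose rows are independent and uniform on $S^{k-1}$ then has these three properties. So Theorem \ref{thm:lift} extends the sphere construction of \cite{GLPT} to every convex body. The next proposition says that in each direction the general construction does at least as well as $\Theta$.

\begin{proposition} \label{prop:one-point}
Let $K$ and $T$ be as in Theorem \ref{thm:lift}. Then, for all $\theta\in S^{k-1}$ and $0<\gamma<\pi/2$,
\begin{align} \label{eq:one-point}
\mathbb P(\|T\theta\|_K\ls\cos\gamma)\ls(1-v_k(\gamma))^n.
\end{align}
If $K$ is symmetric, then
\begin{align} \label{eq:one-point-sym}
\mathbb P(\|T\theta\|_K\ls\cos\gamma)\ls(1-2v_k(\gamma))^n=\mathbb P(\|\Theta\theta\|_\infty\ls\cos\gamma).
\end{align}
\end{proposition}

\noindent{\it Proof.} By property (ii) we may assume that $\theta=e_1$. Set $\ell=k-2\gr 1$ and let $S$ consist of the first $\ell$ columns of $T$. Then $Te_1=Se_1$, and $S$ is uniform in $\mathcal B_\ell(K)$. Since $\|Se_1\|_K=\max_{w\in K^\circ}\langle S^\ast w,e_1\rangle$, a matrix $S\in\mathcal B_\ell(K)$ satisfies $\|Se_1\|_K\ls\cos\gamma$ exactly when $S^\ast(K^\circ)$ is contained in
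\begin{align} \label{eq:D}
D:=\{u\in B_2^\ell:\langle u,e_1\rangle\ls\cos\gamma\}.
\end{align}
By \eqref{eq:arch} we have $|D|=s^\ell|B_2^\ell|$ with $s^\ell=1-v_k(\gamma)$. Lemma \ref{lem:BLL} now yields
\begin{align*}
\mathbb P(\|Te_1\|_K\ls\cos\gamma)\ls\frac{|\mathcal B_\ell(sK)|}{|\mathcal B_\ell(K)|}=s^{n\ell}=(1-v_k(\gamma))^n.
\end{align*}
If $K$ is symmetric, then so is $S^\ast(K^\circ)$. We may therefore replace $D$ by $D\cap(-D)$, whose volume is $(1-2v_k(\gamma))|B_2^\ell|$. The equality in \eqref{eq:one-point-sym} follows from the independence of the rows of $\Theta$. \prend

\medskip

To pass from one direction to all directions we use the next lemma, which takes the place of the usual net argument.

\begin{lemma} \label{lem:all}
Let $K$ be a convex body in $\mathbb R^n$, $k\gr 3$ and $L>0$. Let $T$ be a random element of $\mathcal B_k(K)$ such that
\begin{align*}
\mathbb P(\|T\theta\|_K\ls\cos\gamma)\ls e^{-Lv_k(\gamma)}\quad\text{for all }\theta\in S^{k-1},\ 0<\gamma<\pi/2.
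\end{align*}
Then, for every $0<\alpha<\pi/2$,
\begin{align*}
\mathbb P\left(\min_{\theta\in S^{k-1}}\|T\theta\|_K\ls\cos\alpha\right)\ls\frac{k^{k-1}}{v_k(\alpha)}\exp\left(-\frac{Lv_k(\alpha)}e\right).
\end{align*}
\end{lemma}

\noindent{\it Proof.} We begin with a deterministic observation.

\smallskip

\noindent{\it Claim.} Let $T\in\mathcal B_k(K)$ and $\theta_0\in S^{k-1}$ satisfy $\|T\theta_0\|_K\ls\cos\alpha$. If $\theta\in S^{k-1}$ makes an angle $\tau\ls\alpha$ with $\theta_0$, then $\|T\theta\|_K\ls\cos(\alpha-\tau)$.

\smallskip

\noindent{\it Proof of Claim.} Extend the arc from $\theta_0$ to $\theta$ until it reaches a point $\eta\in S^{k-1}$ at angle $\alpha$ from $\theta_0$. Then $(\sin\alpha)\theta=\sin(\alpha-\tau)\theta_0+(\sin\tau)\eta$, with nonnegative coefficients. Since $\|T\eta\|_K\ls 1$, we get
\begin{align*}
\sin\alpha\,\|T\theta\|_K\ls\sin(\alpha-\tau)\cos\alpha+\sin\tau=\sin\alpha\cos(\alpha-\tau),
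\end{align*}
as claimed.

\smallskip

Set $\gamma=(1-\frac1k)\alpha$. By the Claim, on the event $\{\min_\theta\|T\theta\|_K\ls\cos\alpha\}$ the set $\{\theta:\|T\theta\|_K\ls\cos\gamma\}$ contains a cap of radius $\alpha/k$. Fubini's theorem then gives
\begin{align*}
v_k(\alpha/k)\,\mathbb P\left(\min_\theta\|T\theta\|_K\ls\cos\alpha\right)\ls\int_{S^{k-1}}\mathbb P(\|T\theta\|_K\ls\cos\gamma)\,d\sigma(\theta)\ls e^{-Lv_k(\gamma)}.
\end{align*}
By Lemma \ref{lem:caps}(iii), we have $v_k(\alpha/k)\gr k^{-(k-1)}v_k(\alpha)$ and $v_k(\gamma)\gr(1-\frac1k)^{k-1}v_k(\alpha)\gr v_k(\alpha)/e$. The lemma follows. \prend

\bigskip

\noindent{\it Proof of Theorem \ref{thm:main}.} Let $K$ be a convex body in $\mathbb R^n$ and let $T$ be given by Theorem \ref{thm:lift}. By \eqref{eq:one-point}, Lemma \ref{lem:all} applies with $L=n$. Hence, with probability at least $1-k^{k-1}v^{-1}e^{-nv/e}$,
\begin{align} \label{eq:good}
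\frac{\|u\|_2}{1+\varepsilon}\ls\|Tu\|_K\ls\|u\|_2\quad\text{for all }u\in\mathbb R^k.
\end{align}
This probability is positive as soon as $n>\frac ev\log\frac{k^{k-1}}v$. A matrix satisfying \eqref{eq:good} is injective, and \eqref{eq:section} holds with $F=T(\mathbb R^k)$ and $\mathcal E=T(B_2^k)$. This proves the upper bound in \eqref{eq:main}.

The lower bound is the standard computation for the cube. If $T\in\mathcal B_k([-1,1]^n)$, then the rows $a_i$ of $T$ lie in $B_2^k$. Each set $\{\theta:|\langle a_i,\theta\rangle|\gr\cos\gamma\}$ is then contained in two caps of radius $\gamma$, and so
\begin{align} \label{eq:cube}
\sigma(\{\theta:\|T\theta\|_\infty\gr\cos\gamma\})\ls 2nv_k(\gamma),\qquad 0<\gamma<\pi/2.
\end{align}
If the cube satisfies \eqref{eq:section}, write $\mathcal E=T(B_2^k)$. Then $\|T\theta\|_\infty\gr\cos\alpha$ for every $\theta\in S^{k-1}$, and \eqref{eq:cube} gives $2nv\gr 1$.

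Finally, $\sin^2\alpha=\varepsilon(2+\varepsilon)/(1+\varepsilon)^2$ is always at most $2\varepsilon$, and it is at least $\varepsilon$ when $\varepsilon\ls 1/2$. For such $\varepsilon$, Lemma \ref{lem:caps}(i) gives
\begin{align} \label{eq:v-eps}
(2\varepsilon)^{-\frac{k-1}2}\ls\frac1{2v}\ls k\,\varepsilon^{-\frac{k-1}2}.
\end{align}
Thus the right-hand side of \eqref{eq:main} is at most $Ck^2\varepsilon^{-(k-1)/2}\log(k/\varepsilon)$, and \eqref{eq:main-2} follows. \prend

\begin{remark}
Let $n\gr k\gr 3$ and let $C\gr 1$ be as in \eqref{eq:main-2}. If $\varepsilon:=C(\frac{\log n}n)^{2/(k-1)}\ls\frac12$, then $\log\frac1\varepsilon\ls\log n$, and so $N(k,\varepsilon)\ls n$. Hence every $n$-dimensional normed space has a $k$-dimensional subspace $F$ with
\begin{align*}
d(F,\ell_2^k)\ls 1+C\left(\frac{\log n}n\right)^{\frac2{k-1}}.
\end{align*}
On the other hand, every $k$-dimensional subspace $F$ of $\ell_\infty^n$ has $d(F,\ell_2^k)\gr 1+\frac12n^{-2/(k-1)}$.
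\end{remark}

\subsection{Several bodies and spherical sections}

Klartag and Moshe \cite[\S3]{KM} introduced a choice of ``balancing scales'' in order to treat several bodies at once, and used it to replace the ellipsoid by a ball. Their device is compatible with the lifting, provided that the scales are chosen in dimension $k-2$.

\begin{theorem} \label{thm:several}
Let $k,\varepsilon,v$ be as in Theorem \ref{thm:main}, and let $K_1,\ldots,K_m$ be convex bodies in $\mathbb R^n$, where
\begin{align*}
n>\frac{em}v\log\frac{mk^{k-1}}v.
\end{align*}
Then there exist $r_1,\ldots,r_m>0$, a $k$-dimensional subspace $F$ and a centered ellipsoid $\mathcal E\subseteq F$ such that $\mathcal E\subseteq(r_jK_j)\cap F\subseteq(1+\varepsilon)\mathcal E$ for all $j$.
\end{theorem}

\noindent{\it Proof.} Let $\ell=k-2$, and for $t\in(0,\infty)^m$ set $V(t)=|\mathcal B_\ell(t_1K_1\cap\cdots\cap t_mK_m)|$. This function is positive, continuous and homogeneous of degree $n\ell$, and it satisfies $V(t)\ls(\min_jt_j)^{n\ell}\max_j|\mathcal B_\ell(K_j)|$. Hence it attains its maximum over $\{t:\prod_jt_j=1\}$ at some point $r$. After replacing each $K_j$ by $r_jK_j$, homogeneity gives
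\begin{align} \label{eq:balance}
V(t)\ls(t_1\cdots t_m)^{n\ell/m}\,V(1,\ldots,1),\qquad t\in(0,\infty)^m.
\end{align}
Let $T$ be given by Theorem \ref{thm:lift} for $K=\bigcap_jK_j$. Fix $j$ and $\gamma$, and let $D$ and $s$ be as in the proof of Proposition \ref{prop:one-point}. If $S\in\mathcal B_\ell(K)$ and $\|Se_1\|_{K_j}\ls\cos\gamma$, then $S^\ast(K_j^\circ)\subseteq D$ and $S^\ast(K_i^\circ)\subseteq B_2^\ell$ for $i\neq j$. So Lemma \ref{lem:BLL} and \eqref{eq:balance} show that, for every $\theta\in S^{k-1}$,
\begin{align*}
\mathbb P(\|T\theta\|_{K_j}\ls\cos\gamma)\ls\frac{V(1,\ldots,s,\ldots,1)}{V(1,\ldots,1)}\ls s^{n\ell/m}=(1-v_k(\gamma))^{n/m}.
\end{align*}
Apply Lemma \ref{lem:all} to each $K_j$ with $L=n/m$, and take a union bound over $j$. With positive probability \eqref{eq:good} holds for all the bodies $K_j$, and we conclude as before. \prend

\begin{corollary}
Let $k\gr 3$, $0<\varepsilon\ls 1/2$ and $n\gr(C/\varepsilon)^{(k-1)/2}\log\frac1\varepsilon$. For every convex body $K$ in $\mathbb R^n$ there exist a $k$-dimensional subspace $F$ and $r>0$ such that
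\begin{align*}
rB_2^n\cap F\subseteq K\cap F\subseteq(1+\varepsilon)rB_2^n\cap F.
\end{align*}
\end{corollary}

\noindent{\it Proof.} Apply Theorem \ref{thm:several} to $K$ and $B_2^n$, with $\varepsilon/3$ in place of $\varepsilon$. Its hypothesis holds by \eqref{eq:v-eps} if $C$ is large enough. Since $(1+\varepsilon/3)^2\ls 1+\varepsilon$, we may take $r=r_2/(r_1(1+\varepsilon/3))$. \prend

\medskip
\section{On the extremality of the cube}

The two sides of \eqref{eq:main} differ by a factor of at most $Ck\log(k/\sin\alpha)$. Here we present two statements in which this factor does not appear. The first concerns the distortion averaged over the sphere. For a normed space $X$ we define
\begin{align*}
\delta_k(X):=\min\left\{\int_{S^{k-1}}(1-\|T\theta\|_X)\,d\sigma(\theta)\ :\ \|T:\ell_2^k\to X\|\ls 1\right\}.
\end{align*}

\begin{theorem} \label{thm:mean}
For all $k\gr 3$ and $n\gr 1$ we have
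\begin{align*}
\frac18\,n^{-\frac2{k-1}}\ls\delta_k(\ell_\infty^n)\ls\sup_{\dim X=n}\delta_k(X)\ls 3\,n^{-\frac2{k-1}}.
\end{align*}
\end{theorem}

\noindent{\it Proof.} If $0<t<1$ and $\cos\gamma=1-t$, then $t\ls\sin^2\gamma\ls 2t$. Let $T$ be given by Theorem \ref{thm:lift} for the unit ball of $X$. By \eqref{eq:one-point-sym} and Lemma \ref{lem:caps}(i), for every $\theta\in S^{k-1}$,
\begin{align*}
\mathbb E(1-\|T\theta\|_X)\ls\int_0^\infty\exp\left(-\frac{n\,t^{(k-1)/2}}{k-1}\right)dt=\Gamma\left(1+\frac2{k-1}\right)\left(\frac{k-1}n\right)^{\frac2{k-1}}\ls e^{2/e}\,n^{-\frac2{k-1}}.
\end{align*}
Integrating over $\theta$ gives the upper bound. For the lower bound take $t=\frac12(2n)^{-2/(k-1)}$. By \eqref{eq:cube} and Lemma \ref{lem:caps}(i), every contraction $T:\ell_2^k\to\ell_\infty^n$ satisfies
\begin{align*}
\sigma(\{\theta:\|T\theta\|_\infty\gr 1-t\})\ls n(2t)^{\frac{k-1}2}=\frac12.
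\end{align*}
Hence $\delta_k(\ell_\infty^n)\gr t/2\gr\frac18n^{-2/(k-1)}$. \prend

\medskip

The second statement concerns the largest dimension of a $(1+\varepsilon)$-Euclidean subspace. For small $\varepsilon$, no space falls short of $\ell_\infty^n$ by more than one dimension.

\begin{theorem}
Let $n>k\gr 3$ and $0<\varepsilon\ls(16\log n)^{-2}$. If $\ell_\infty^n$ has a subspace $E$ with $d(E,\ell_2^{k+1})\ls 1+\varepsilon$, then every $n$-dimensional normed space has a subspace $F$ with $d(F,\ell_2^k)\ls 1+\varepsilon$.
\end{theorem}

\noindent{\it Proof.} Let $\alpha$ and $v=v_k(\alpha)$ be as in Theorem \ref{thm:main}, and set $s=\sin\alpha$. Then $s\ls\sqrt{2\varepsilon}\ls 1/(11\log n)$. The hypothesis and \eqref{eq:cube} give $2nv_{k+1}(\alpha)\gr 1$. By Lemma \ref{lem:caps}, this implies
\begin{align*}
s^{-k}\ls n\quad\text{and}\quad 1/v\ls 2ns\ls n.
\end{align*}
The first inequality shows that $k\ls\log n\ls 1/s$, and hence $k^{k-1}\ls s^{-k}\ls n$. Therefore
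\begin{align*}
\frac ev\log\frac{k^{k-1}}v\ls 4e\,ns\log n\ls\frac{4e}{11}\,n<n.
\end{align*}
As we saw in the proof of Theorem \ref{thm:main}, this suffices for \eqref{eq:good}. \prend

\subsection{A remark on the logarithmic factor} \label{sec:log}

It is natural to expect that $N(k,\varepsilon)\ls(C/\varepsilon)^{(k-1)/2}$ for all $k$ and all $\varepsilon\ls 1/2$. Theorem \ref{thm:main} proves this for $k\gr\log\log\frac1\varepsilon$, and Theorem \ref{thm:mean} proves its averaged form. For fixed $k\gr 3$ and $\varepsilon\to0$ it remains open.

The logarithm is needed for the random model itself. Fix $k$, and choose $q\gr c_k\varepsilon^{-(k-1)/2}$ points $\theta_i\in S^{k-1}$ so that the caps of radius $\alpha$ around the points $\pm\theta_i$ are pairwise disjoint. If $\Theta$ satisfies \eqref{eq:good} for the cube, then each of these $q$ pairs of caps contains a row of $\Theta$. By the coupon collector's problem, this is unlikely unless $n\gtrsim q\log q$. Removing the logarithm thus calls for a construction which, for the cube, spreads the rows more evenly than independent sampling does.

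\medskip
\section{An Archimedes theorem for inscribed ellipsoids}

In this section we prove Theorem \ref{thm:lift}. We first replace the constraint $T(B_2^k)\subseteq K$ by a polynomial potential, for which the lifted measure has an explicit density, and then pass to the limit.

For a real polynomial $\Psi$ on $\mathbb R^n$ and a matrix $T\in\mathbb R^{n\times k}$, with $k\gr 1$ arbitrary, we set
\begin{align} \label{eq:WM}
W_\Psi(T):=\mathbb E\,\Psi(TZ),\qquad M_\Psi(T):=\mathbb E\,[(\nabla^2\Psi)(TZ)],\qquad Z\sim N({\bf 0},I_k).
\end{align}
Thus $M_\Psi(T)$ is a symmetric $n\times n$ matrix. Both expressions are linear in $\Psi$, polynomial in $T$, and unchanged when $T$ is replaced by $TU$ with $U\in O(k)$. We call $\Psi$ {\it strongly convex} if $\nabla^2\Psi\gr\delta I_n$ on $\mathbb R^n$ for some $\delta>0$. In that case, since $TZ$ is centered,
\begin{align} \label{eq:growth}
M_\Psi(T)\gr\delta I_n,\qquad W_\Psi(T)\gr\Psi(0)+\frac\delta2\|T\|_{\rm HS}^2.
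\end{align}
So every integrand in \S\ref{sec:DH} is bounded by a polynomial times a Gaussian density. This justifies the integrations by parts and the differentiation under the integral sign.

\subsection{Integrating out two columns} \label{sec:DH}

When $k=2$ we write $T=(x,y)$ with $x,y\in\mathbb R^n$, and $Z=(g_1,g_2)$, so that $TZ=g_1x+g_2y$.

\begin{proposition} \label{prop:DH}
For every strongly convex polynomial $\Psi$ on $\mathbb R^n$,
\begin{align} \label{eq:DH}
\int_{\mathbb R^{2n}}\det M_\Psi(x,y)\,e^{-W_\Psi(x,y)}\,dx\,dy=(2\pi)^ne^{-\Psi(0)}.
\end{align}
\end{proposition}

Identity \eqref{eq:DH} is an instance of the Duistermaat-Heckman formula \cite{DH}. Indeed, $\sum_{i,j}(M_\Psi)_{ij}\,dx_i\wedge dy_j$ is a symplectic form, for which $W_\Psi$ generates the rotations $(x,y)\mapsto(x,y)U$, $U\in SO(2)$, and the origin is the only fixed point. The use of such identities to remove two dimensions goes back to Parisi and Sourlas \cite{PS}. It was carried out rigorously for branched polymers by Brydges and Imbrie \cite{BI}; see also \cite{KW}, where Archimedes' theorem plays a role, and \cite{Hel}. We give a direct proof of \eqref{eq:DH}, based on the following lemma.

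\begin{lemma} \label{lem:parts}
Let $\Psi$ be a strongly convex polynomial on $\mathbb R^n$. Write $M=M_\Psi$, $W=W_\Psi$ and $d\mu=\det M\,e^{-W}dx\,dy$. Then, for every polynomial $f$ on $\mathbb R^{2n}$,
\begin{align*}
\int{\rm tr}(M^{-1}\nabla_x^2f)\,d\mu=\int\langle x,\nabla_xf\rangle\,d\mu,\qquad\int{\rm tr}(M^{-1}\nabla_y^2f)\,d\mu=\int\langle y,\nabla_yf\rangle\,d\mu.
\end{align*}
\end{lemma}

\noindent{\it Proof.} By symmetry it suffices to prove the first identity. Gaussian integration by parts in $g_1$ gives
\begin{align} \label{eq:gradW}
\nabla_xW=\mathbb E\,[g_1\nabla\Psi(g_1x+g_2y)]=Mx.
\end{align}
Let $M^{ij}$ denote the entries of $M^{-1}$, and let $Q=(\det M)M^{-1}$. The matrix $Q$ is symmetric and has polynomial entries. The quantity
\begin{align*}
M_{abj}:=\frac{\partial M_{ab}}{\partial x_j}=\mathbb E\,[g_1(\partial_a\partial_b\partial_j\Psi)(g_1x+g_2y)]
\end{align*}
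is symmetric in $a,b,j$. Differentiating the determinant and the inverse, we obtain for every $i$
\begin{align} \label{eq:piola}
\sum_j\frac{\partial Q_{ij}}{\partial x_j}=\det M\sum_{a,b,j}\left(M^{ij}M^{ab}-M^{ia}M^{bj}\right)M_{abj}=0,
\end{align}
because exchanging the indices $a$ and $j$ turns the second sum into the first. From \eqref{eq:gradW} and \eqref{eq:piola} we get
\begin{align*}
\sum_j\frac\partial{\partial x_j}\left(Q_{ij}e^{-W}\right)=-(QMx)_i\,e^{-W}=-x_i\det M\,e^{-W}.
\end{align*}
Multiply by $\partial f/\partial x_i$, sum over $i$, and integrate by parts. \prend

\bigskip

\noindent{\it Proof of Proposition \ref{prop:DH}.} Adding a constant to $\Psi$ multiplies both sides of \eqref{eq:DH} by the same factor, so we may assume that $\Psi(0)=0$. Let $\Psi_0(z)=\frac12\|z\|_2^2$ and $\Phi=\Psi-\Psi_0$, and set $\Psi_t=\Psi_0+t\Phi$ for $0\ls t\ls 1$. These polynomials vanish at the origin and are strongly convex with a common $\delta$. Let $\mu_t$ be the measure associated with $\Psi_t$ in Lemma \ref{lem:parts}, and let $I(t)$ be its total mass. Since $M_{\Psi_0}=I_n$ and $W_{\Psi_0}=\frac12(\|x\|_2^2+\|y\|_2^2)$, we have $I(0)=(2\pi)^n$. Moreover,
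\begin{align} \label{eq:deriv}
I'(t)=\int\left[{\rm tr}(M_{\Psi_t}^{-1}M_\Phi)-W_\Phi\right]d\mu_t.
\end{align}

\noindent{\it Claim.} If $P$ is a homogeneous polynomial of degree $q\gr 1$ on $\mathbb R^n$, then
\begin{align*}
\int{\rm tr}(M_{\Psi_t}^{-1}M_P)\,d\mu_t=\int W_P\,d\mu_t.
\end{align*}

\noindent{\it Proof of Claim.} The polynomial $W_P$ is homogeneous of degree $q$ in $(x,y)$, so
\begin{align} \label{eq:euler}
\langle x,\nabla_xW_P\rangle+\langle y,\nabla_yW_P\rangle=qW_P.
\end{align}
If $h$ is a homogeneous polynomial of degree $d$ on $\mathbb R^2$, then Gaussian integration by parts gives $\mathbb E[(g_1^2+g_2^2)h(g_1,g_2)]=(d+2)\,\mathbb Eh(g_1,g_2)$. Applying this with $d=q-2$ to the entries of $(\nabla^2P)(g_1x+g_2y)$, we get
\begin{align} \label{eq:laplace}
\nabla_x^2W_P+\nabla_y^2W_P=\mathbb E\,[(g_1^2+g_2^2)(\nabla^2P)(g_1x+g_2y)]=qM_P.
\end{align}
(For $q=1$ all the terms vanish.) This is the step that requires exactly two columns. Now add the two identities of Lemma \ref{lem:parts} for $f=W_P$, use \eqref{eq:euler} and \eqref{eq:laplace}, and divide by $q$. The Claim follows.

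\smallskip

Since $\Phi(0)=0$, the polynomial $\Phi$ is a sum of homogeneous polynomials of positive degree. By the Claim and linearity, the right-hand side of \eqref{eq:deriv} vanishes. Thus $I(1)=I(0)=(2\pi)^n$. \prend

\begin{corollary} \label{cor:marginal}
Let $\Psi$ be a strongly convex polynomial on $\mathbb R^n$ and let $k\gr 3$. Then, for every $S\in\mathbb R^{n\times(k-2)}$,
\begin{align*}
\int_{\mathbb R^{2n}}\det M_\Psi(S,x,y)\,e^{-W_\Psi(S,x,y)}\,dx\,dy=(2\pi)^ne^{-W_\Psi(S)},
\end{align*}
where $(S,x,y)\in\mathbb R^{n\times k}$ is obtained by appending the columns $x$ and $y$ to $S$.
\end{corollary}

\noindent{\it Proof.} Let $\widetilde\Psi(z)=\mathbb E\,\Psi(SZ'+z)$, where $Z'\sim N({\bf 0},I_{k-2})$. This is a strongly convex polynomial, and it satisfies
\begin{align*}
W_{\widetilde\Psi}(x,y)=W_\Psi(S,x,y),\qquad M_{\widetilde\Psi}(x,y)=M_\Psi(S,x,y),\qquad\widetilde\Psi(0)=W_\Psi(S).
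\end{align*}
Apply Proposition \ref{prop:DH} to $\widetilde\Psi$. \prend

\subsection{From polynomials to convex bodies}

It remains to choose potentials for which $e^{-W_\Psi(S)}$ approximates the indicator function of $\mathcal B_{k-2}(K)$.

\medskip

\noindent{\it Proof of Theorem \ref{thm:lift}.} For even integers $p\gr 2$ consider the strongly convex polynomials
\begin{align*}
\Psi_p(z):=\frac1{\mathbb Eg^p}\int_{K^\circ}\langle z,w\rangle^p\,dw+\frac1p\|z\|_2^2,\qquad g\sim N(0,1),
\end{align*}
and write $W_p$ and $M_p$ for the functions \eqref{eq:WM} associated with $\Psi_p$. Let $\nu_p$ be the probability measure on $\mathbb R^{n\times k}$ whose density is proportional to
\begin{align*}
\det M_p(T)\,e^{-W_p(T)}.
\end{align*}
By \eqref{eq:growth} this function is positive and integrable. The measure $\nu_p$ is invariant under $T\mapsto TU$ for every $U\in O(k)$. By Corollary \ref{cor:marginal}, the matrix $S$ of the first $k-2$ columns has density proportional to $e^{-W_p(S)}$ under $\nu_p$, where
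\begin{align*}
W_p(S)=\int_{K^\circ}\|S^\ast w\|_2^p\,dw+\frac1p\|S\|_{\rm HS}^2.
\end{align*}

Now let $p\to\infty$. If $S$ lies in the interior of $\mathcal B_{k-2}(K)$, then $\max_{w\in K^\circ}\|S^\ast w\|_2<1$, and so $W_p(S)\to0$. If $S\notin\mathcal B_{k-2}(K)$, then $\|S^\ast w\|_2>1$ on a subset of $K^\circ$ of positive measure, and so $W_p(S)\to\infty$. The boundary of $\mathcal B_{k-2}(K)$ has measure zero. Also, $t^p\gr t^2-1$ for $t\gr 0$, whence
\begin{align*}
e^{-W_p(S)}\ls\exp\left(|K^\circ|-\int_{K^\circ}\|S^\ast w\|_2^2\,dw\right).
\end{align*}
The right-hand side is integrable in $S$, because $K^\circ$ has non-empty interior. By dominated convergence, the law of $S$ under $\nu_p$ converges in total variation to the uniform measure on $\mathcal B_{k-2}(K)$.

Since $k-2\gr 1$, the laws of the first column are in particular tight. By invariance all $k$ columns have the same law, so the sequence $(\nu_p)$ is tight. Let $T$ be distributed according to a weak limit point of this sequence. Properties (ii) and (iii) pass to the limit.

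By (iii) we have $Te_1\in K$ almost surely. By (ii), it follows that $T\theta\in K$ almost surely, for each fixed $\theta\in S^{k-1}$. Applying this to a countable dense subset of the sphere, and using that $K$ is closed and convex, we conclude that $T(B_2^k)\subseteq K$ almost surely. This is property (i). \prend

\bigskip

\end{document}
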